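\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{assumpt}{Assumption}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\inner}[1]{\left\langle #1\right\rangle}

\title{Definable Lipschitz Functions Are Differences of Convex Functions,\\ with Complexity and Stability Guarantees for Adam}
\author{Claude}
\date{Autonomous unpublished manuscript}

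\begin{document}
\maketitle

\begin{abstract}
We prove that every Lipschitz function definable in an o-minimal structure, and in particular every semialgebraic Lipschitz function, is a difference of two Lipschitz convex functions. The constants are uniform over definable families. The two convex functions can be chosen so that the difference of their subdifferentials contains a prescribed definable conservative field, such as the one produced by automatic differentiation. This turns the chain rule for conservative fields into a quantitative estimate, which holds for every data distribution. As a consequence, the original Adam algorithm, with bias correction and a constant stepsize, finds a $(\delta,\epsilon)$-stationary point of a definable loss in $O(\delta^{-1}\epsilon^{-3})$ iterations. For coercive losses of polynomial growth and suitable diminishing stepsizes, we also show that the iterates of Adam are almost surely bounded and cluster only at stationary points, without any Sard-type assumption.
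\end{abstract}

\section{Introduction}

This paper concerns the unconstrained stochastic problem
\begin{equation}\label{UNP}\tag{UNP}
\min_{x\in\Rn}\quad f(x):=\E_{s\sim P}[f_s(x)],
\end{equation}
where $s$ is a data sample and each $f_s$ is locally Lipschitz but need not be smooth, convex or Clarke regular. The main example is the loss of a neural network with ReLU-type units. Such losses are definable in an o-minimal structure, and the output of automatic differentiation (AD) belongs to a definable conservative field. These two facts underlie the asymptotic theory of stochastic subgradient methods \citep{davis2020,bolte2021}.

\citet{xiao2024} extended that theory to Adam \citep{kingma2015} and its variants. They proved that cluster points are stationary, provided that the iterates are bounded and the critical values of $f$ have empty interior (the weak Sard property). They left two problems open: to prove the boundedness, and to establish a complexity bound. Table~\ref{Table_intro} compares their result with the finite-time results now available. It suggests the following question.
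\begin{quote}
Is definability enough to give Adam, run with an ordinary stepsize, quantitative guarantees on nonsmooth losses?
\end{quote}

\begin{table}[tb]
\centering\scriptsize
\begin{tabular}{l|llll}
\hline
 & Objective & Method & Extra requirement & Guarantee\\ \hline
This paper & Mean of a definable family & Adam & $\beta_1$ close to $1$ & $O(\delta^{-1}\epsilon^{-3})$\\
\citet{xiao2024} & Mean of definable functions & Adam family & Boundedness, weak Sard & Asymptotic\\
\citet{cutkosky2023} & Lipschitz & Online conversion & Random query points & $O(\delta^{-1}\epsilon^{-3})$\\
\citet{liu2026} & Lipschitz & Adam & Random stepsizes & Rate $T^{-2/13}$\\
\citet{chzhen2026} & Polynomially bounded & Subgradient & Boundedness, no noise & Rate $T^{-2/(3R+8)}$\\ \hline
\end{tabular}
\caption{\small Guarantees for nonsmooth nonconvex problems. The last two rows use different measures of stationarity, and $R\le n$ is the rank of a stratification.}
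\label{Table_intro}
\end{table}

\subsection{Challenges from the Chain Rule}

A conservative field satisfies the chain rule along curves. An algorithm sees only a Riemann sum of the corresponding path integral, and the definition gives no bound on the error of that sum.

One remedy is to randomize, so that the error has mean zero. This yields $O(\delta^{-1}\epsilon^{-3})$ bounds for Goldstein stationarity \citep{zhang2020,cutkosky2023}, an order that is optimal over the class of Lipschitz functions \citep{cutkosky2023,kornowski2026}. In this way \citet{liu2026} obtained a rate for Adam when each stepsize is multiplied by an independent exponential variable, and asked whether a constant stepsize can be handled. Some structure is needed for this, because deterministic methods that use only gradients have no finite-time guarantee over all Lipschitz functions \citep{jordan2023}.

Another remedy is to follow the iterates through a Lipschitz stratification \citep{lai2025,chzhen2026}. This requires a polynomially bounded structure, and the resulting exponent deteriorates with the rank of the stratification. Moreover, the mean $f$ in \eqref{UNP} is in general not definable when $P$ is arbitrary.

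\subsection{Challenges from Convex Decompositions}

For a convex function the error of the Riemann sum is controlled by monotonicity of the subdifferential. The same is therefore true for a difference of convex (DC) functions. The DC class is stable under composition and finite continuous selection \citep{hartman1959,vesely1989,bacak2011}, and \citet{kong2024} gave a deterministic line-search method with a complexity bound on it.

These rules cover functions assembled from convex and $C^2$ blocks. They do not cover a general semialgebraic Lipschitz function, such as a distance function or an optimal value function. A stratification cuts such a function into smooth pieces, but the Hessian can blow up at the boundary of a piece. The usual estimate, the reciprocal of the distance to the boundary, is not integrable. To our knowledge, it was not known whether these functions are DC.

\subsection{Contributions}

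Our main result is that they are, in every o-minimal structure (Theorem~\ref{The_DC}). Thus a definable function on an open convex set is DC if and only if it is locally Lipschitz. The proof is an induction on the dimension. On each piece of a suitable decomposition we find a direction in which the second derivative dominates the whole Hessian. The level sets of the derivative in that direction are then Lipschitz graphs. This expresses the function as an integral of ReLUs of definable Lipschitz functions in one variable fewer.

We then show that every definable conservative field lies in a difference of two convex subdifferentials, with one constant $K$ for a whole definable family and for all radii (Theorem~\ref{The_field}). It follows that the error in the chain rule along any finite sequence is bounded by the sum of its second differences (Proposition~\ref{Prop_chain}).

Momentum makes second differences small, and this gives two applications. The first is an $O(\delta^{-1}\epsilon^{-3})$ bound for Adam with a constant stepsize (Theorem~\ref{The_complexity}). The second is almost sure boundedness and stationarity without the weak Sard property (Theorem~\ref{The_stability}). For Adam on definable losses, these results answer the two questions of \citet{xiao2024} and the question of \citet{liu2026}.

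\subsection{Organization}

Section~\ref{Section_2} collects notation and standard facts. Section~\ref{Section_3} proves the structure theorems. Sections~\ref{Section_4} and~\ref{Section_5} apply them to the complexity and the stability of Adam, and Section~\ref{Section_6} concludes.

\section{Preliminary}\label{Section_2}

\subsection{Basic Notations}

Norms are Euclidean norms or the induced operator norms. We write $\B_R$ for the open ball of radius $R$ about the origin, with $\B_\infty=\Rn$, and $t_+=\max\{t,0\}$. Products, quotients, powers and absolute values of vectors are taken coordinatewise. A set is \emph{$M$-quasiconvex} if any two of its points $y,y'$ are joined inside it by a path of length at most $M\norm{y-y'}$.

If $F$ is $\Lambda$-Lipschitz on a nonempty set $B$, its McShane extension
\begin{equation}\label{Eq_ext}
\widehat F(x):=\inf_{y\in B}\{F(y)+\Lambda\norm{x-y}\}
\end{equation}
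is $\Lambda$-Lipschitz on the whole space and equals $F$ on $B$. It is convex when $B$ and $F$ are convex.

\subsection{Conservative Field}

\begin{defin}[\citealp{bolte2021}]\label{Defin_field}
Let $\D:\Rn\rightrightarrows\Rn$ be locally bounded, with closed graph and nonempty values. It is a \emph{conservative field} for $F:\Rn\to\R$ if, for every absolutely continuous $\gamma:[0,1]\to\Rn$,
\[
F(\gamma(1))-F(\gamma(0))=\int_0^1\max_{v\in\D(\gamma(t))}\inner{v,\gamma'(t)}\,\mathrm dt=\int_0^1\min_{v\in\D(\gamma(t))}\inner{v,\gamma'(t)}\,\mathrm dt .
\]
\end{defin}

Let $\partial F$ denote the Clarke subdifferential. We use the following results of \citet{bolte2021}. Almost everywhere $\D=\{\nabla F\}$, and everywhere $\partial F\subseteq\conv\D$. Conservativity is preserved by convex hulls, linear combinations and the chain rule.

A point $x$ is \emph{$(\delta,\epsilon)$-stationary} for $\D$ if the convex hull of $\bigcup_{\norm{y-x}\le\delta}\D(y)$ contains a vector of norm at most $\epsilon$. For $\D=\partial F$ this is Goldstein stationarity.

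\subsection{Definable Families}

Fix an arbitrary o-minimal structure on the real field. A family of sets $\{A_s\}$ is \emph{definable} if $\{(s,x):x\in A_s\}$ is definable. Families of functions and of set-valued mappings are definable if their graphs form a definable family. The following facts are standard \citep{vdd1998,vdd1996}.

\begin{enumerate}
\item[(O1)] First-order constructions preserve definable families. Examples are interiors, infima, derivatives, the set where a function is $C^2$, and the set where $A_s$ is a $C^1$ submanifold of a given dimension.
\item[(O2)] Given a definable family $\{A_s\}$, there are finitely many definable families whose nonempty members are $C^1$ cells and partition $A_s$ for every $s$. Cells are connected. Hence the number of connected components of $A_s$ is bounded in $s$.
\item[(O3)] The boundary of a definable subset of $\Rn$ is nowhere dense. A definable function on an open set is $C^2$ on a dense open subset. A definable set of dimension at most $d$ is a $d$-dimensional $C^1$ submanifold near each of its points outside a definable set of dimension less than $d$. A definable function on such a manifold is continuous outside a definable set of dimension less than $d$.
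\item[(O4)] A definable set-valued mapping with nonempty values has a definable selection.
\end{enumerate}

\subsection{Differences of Convex Functions}

We write $F\in\DC(C)$ if $F=\psi_1-\psi_2$ on $\Rn$, where $\psi_1,\psi_2$ are convex and $\Lip\psi_1+\Lip\psi_2\le C$. This property is unchanged by orthogonal changes of coordinates and by adding dummy variables. The next lemma is classical. Its third part is a form of the mixing lemma of \citet{vesely1989}.

\begin{lem}\label{Le_DC}
\begin{enumerate}
\item If $F\in\DC(C)$, $F'\in\DC(C')$ and $\lambda\in\R$, then $\lambda F+F'\in\DC(|\lambda|C+C')$ and $F_+\in\DC(2C)$.
\item The class $\DC(C)$ is closed under finite pointwise limits.
\item Let $U$ be open and convex, let $F:U\to\R$, and let $F_1,\dots,F_N\in\DC(C)$. Suppose that every segment in $U$ can be cut into finitely many closed segments, on each of which $F$ equals some $F_i$. Then $F$ agrees on $U$ with a member of $\DC(3N^3C)$.
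\end{enumerate}
\end{lem}
\begin{proof}
The first part follows from $(\psi_1-\psi_2)_+=\max\{\psi_1,\psi_2\}-\psi_2$. For the second, normalize $\psi_2(0)=0$ and apply the Arzel\`a--Ascoli theorem.

For the third, write $F_i=\psi_{1,i}-\psi_{2,i}$ and $h=\sum_i\psi_{2,i}$. The functions $G_i=F_i+h$ are convex and $NC$-Lipschitz. Put $\psi=\sum_{i<j}\max\{G_i,G_j\}$, and restrict all functions to a segment in $U$. The function $F+h+\psi$ is convex on each subsegment. Consider a point where $F+h$ passes from $G_i$ to $G_j$ with $i\ne j$, so that $G_i=G_j$ there. Let $D^\pm$ denote one-sided derivatives at that point. The derivative of $F+h$ jumps by $D^+G_j-D^-G_i$, and that of $\max\{G_i,G_j\}$ jumps by at least $D^+G_i-D^-G_j$. The sum of these two numbers is nonnegative, since $G_i$ and $G_j$ are convex. The other terms of $\psi$ are convex as well, so $F+h+\psi$ is convex on $U$.

Both $F+h+\psi$ and $h+\psi$ have Lipschitz constant at most $NC+N^3C/2$. Extending the former by \eqref{Eq_ext} proves the claim.
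\end{proof}

\section{A Structure Theorem for Definable Functions}\label{Section_3}

\subsection{Splitting into Bands}

Let $\{U_s\}$ be a definable family of bounded open subsets of $\Rn$. A \emph{splitting} of it is a finite collection of definable families of open subsets of $U_s$, possibly empty, whose union is dense in $U_s$ for every $s$. We call these families \emph{pieces}. Splitting each piece again gives a splitting. By (O3), if finitely many definable families of subsets cover $U_s$, then their interiors form a splitting.

A \emph{band} is a set
\[
\{(y,t)\in B\times\R:\ w^-(y)<t<w^+(y)\},
\]
where the \emph{base} $B\subseteq\R^{n-1}$ is open and the \emph{walls} $w^-<w^+$ are $C^1$ on $B$. For $n=1$ the base is a point. Bounded open cells are bands. A definable $C^1$ hypersurface is \emph{$\sigma$-flat with axis $u$} if all its unit normals lie within distance $\sigma$ of $u$ or $-u$.

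The next two lemmas follow the construction of L-regular cells by \citet{kurdyka1992} and \citet{kurdyka2006}. We include proofs because we need one extra condition on the direction of the bands.

\begin{lem}\label{Le_flat}
Let $\sigma>0$. Every definable family of bounded open subsets of $\Rn$ has a splitting in which each piece $\{V_s\}$ has the following property. There are unit vectors $u_1,\dots,u_{2n}$, independent of $s$, such that the boundary of $V_s$ is covered by $2n$ $\sigma$-flat hypersurfaces with these axes and by a definable set of dimension at most $n-2$.
\end{lem}
\begin{proof}
For $n=1$, split into intervals by (O2). For $n>1$, use (O2) to split into bands. Using a finite $\sigma$-net of the unit sphere, split each base so that both walls have $\sigma$-flat graphs with axes independent of $s$. Then split the base again by the induction hypothesis. The boundary of a resulting band with base $B$ lies in the union of the graphs of its two walls and the cylinder over the boundary of $B$. The cylinder over a $\sigma$-flat hypersurface is $\sigma$-flat, and taking cylinders raises dimension by one. This gives $2+2(n-1)$ hypersurfaces, as required.
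\end{proof}

\begin{lem}\label{Le_band}
There are constants $\sigma\in(0,1)$ and $M\ge1$, depending only on $n$, with the following property. Let $A$ be a symmetric matrix with $\norm A=1$. Every definable family of bounded open subsets of $\Rn$ has a splitting in which each piece is a family of bands, in orthonormal coordinates $(y,t)$ that depend on the piece but not on $s$, such that
\begin{enumerate}
\item the bases are $M$-quasiconvex and $\norm{\nabla w^\pm}\le1/\sigma$;
\item the unit vector $e$ of the $t$-axis satisfies $|\inner{Ae,e}|\ge2\sigma$.
\end{enumerate}
Moreover, these bands are $(1+M+2M/\sigma)$-quasiconvex.
\end{lem}
\begin{proof}
For unit vectors $u_1,\dots,u_{2n}$, the polynomial $e\mapsto\inner{Ae,e}\prod_i\inner{u_i,e}$ is not identically zero. Its maximal modulus on the unit sphere is therefore positive, and it depends continuously on $(A,u_1,\dots,u_{2n})$. By compactness it is at least $2\sigma$ for some $\sigma=\sigma(n)>0$. Every factor has modulus at most one, so there is always a unit vector $e$ with
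\begin{equation}\label{Eq_direction}
|\inner{Ae,e}|\ge2\sigma,\qquad|\inner{u_i,e}|\ge2\sigma\quad(1\le i\le2n).
\end{equation}

Apply Lemma~\ref{Le_flat} with this $\sigma$. For each piece $\{V_s\}$, choose $e$ as in \eqref{Eq_direction} and take it as the $t$-axis. By (O2), each vertical line meets $V_s$ in a uniformly bounded number of bounded open intervals. Let $w^-(y)<w^+(y)$ be the endpoints of the $j$-th interval over $y$, and let $B$ be the set of $y$ near which both functions are defined and $C^1$. As $j$ varies, these bands split $V_s$, since the omitted points lie over a nowhere dense set.

The graph of $w^\pm$ lies in the boundary of $V_s$. By (O3), near each point of a dense subset of $B$ this graph is contained in one of the $2n$ flat hypersurfaces, so the two have the same tangent space. By \eqref{Eq_direction}, the unit normal there has $t$-component of modulus at least $\sigma$. Hence $\norm{\nabla w^\pm}\le1/\sigma$ on a dense subset of $B$, and by continuity on all of $B$.

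We now use induction on $n$. For $n=1$ the base is a point. For $n>1$, the last assertion of the lemma in dimension $n-1$ splits the bases into $M$-quasiconvex pieces, with $M$ depending only on $n$.

It remains to prove the last assertion in dimension $n$. Let $(y,t)$ and $(y',t')$ lie in a band, and write $t=(1-\lambda)w^-(y)+\lambda w^+(y)$ with $0<\lambda<1$. Join $y$ to $y'$ in the base by a path of length at most $M\norm{y-y'}$, and lift it to the graph of $(1-\lambda)w^-+\lambda w^+$. Then move vertically to $(y',t')$. The total length is at most $(1+2/\sigma)M\norm{y-y'}+|t-t'|$.
\end{proof}

\subsection{Decomposition into Convex Functions}

\begin{theo}\label{The_DC}
Let $\{f_s\}$ be a definable family of $1$-Lipschitz functions on $\Rn$. Then there is a constant $C$ such that $f_s\in\DC(C)$ for every $s$.
\end{theo}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\sigma$ and $M$ be given by Lemma~\ref{Le_band}. We regard $R\in(0,\infty)$ as an additional parameter and construct a splitting of the family $\{\B_R\}_{s,R}$. No constant below depends on $(s,R)$, and we write $f$ for $f_s$.

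\medskip\noindent\textbf{Step 1: choice of the pieces.}
By (O3), we may restrict to the dense open set on which $f$ is $C^2$. Fix a finite $\sigma$-net of the symmetric matrices of norm one. Split so that, on each piece, either $\nabla^2f=0$, or
\[
\nabla^2f\ne0\quad\text{and}\quad\norm{\frac{\nabla^2f}{\norm{\nabla^2f}}-A}\le\sigma
\]
for a fixed $A$ in the net. Split the pieces of the first kind into open cells. On each such cell, $f$ equals an affine function in $\DC(1)$.

Split the pieces of the second kind by Lemma~\ref{Le_band}, using the matrix $A$. Fix one of the resulting bands $V$, with base $B$ and walls $w^\pm$. Replacing $(f,A)$ by $(-f,-A)$ if necessary, we may assume $\inner{Ae,e}\ge2\sigma$. Then $\partial_t^2f\ge\sigma\norm{\nabla^2f}>0$ on $V$. The $C^1$ function $q:=\partial_tf$ therefore satisfies
\begin{equation}\label{Eq_dominate}
|q|\le1,\qquad\partial_tq>0,\qquad\norm{\nabla_yq}\le\sigma^{-1}\partial_tq\qquad\text{on }V.
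\end{equation}

\noindent\textbf{Step 2: the level sets of $q$ are Lipschitz graphs.}
For $r\in[-1,1]$ and $y\in B$, define
\[
\ell_r(y):=\sup\Big(\{w^-(y)\}\cup\{t\in(w^-(y),w^+(y)):q(y,t)\le r\}\Big).
\]
Then $w^-\le\ell_r\le w^+$, and $\ell_r$ is nondecreasing in $r$. As $q$ is strictly increasing in $t$, for $(y,t)\in V$ we have
\begin{equation}\label{Eq_level}
q(y,t)>r\iff t>\ell_r(y),\qquad\qquad q(y,t)<r\iff t<\ell_r(y).
\end{equation}
Both strict inequalities for $q$ persist under small changes of $y$, and the walls are continuous. Hence $\ell_r$ is continuous on $B$.

By o-minimality, every segment in $B$ consists of finitely many points and intervals, on each of which $\ell_r=w^-$, or $\ell_r=w^+$, or $w^-<\ell_r<w^+$. In the last case $q(y,\ell_r(y))=r$, and the implicit function theorem and \eqref{Eq_dominate} give $\norm{\nabla\ell_r}\le1/\sigma$. The walls obey the same bound. Thus $\ell_r$ is $(1/\sigma)$-Lipschitz on every segment in $B$. Since $B$ is open and $M$-quasiconvex, $\ell_r$ is $\Lambda$-Lipschitz on $B$, where $\Lambda=M/\sigma$. Likewise $w^-$ is $\Lambda$-Lipschitz on $B$, and
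\[
b(y):=f(y,w^-(y))+w^-(y)
\]
is $(1+2\Lambda)$-Lipschitz on $B$.

\medskip\noindent\textbf{Step 3: an integral representation.}
By \eqref{Eq_dominate} and \eqref{Eq_level}, for $(y,t')\in V$,
\[
q(y,t')=-1+\int_{-1}^1\mathbf 1\{t'>\ell_r(y)\}\,\mathrm dr .
\]
Integrating over $t'\in(w^-(y),t)$ gives
\begin{equation}\label{Eq_layer}
f(y,t)=b(y)-t+\int_{-1}^1\big(t-\ell_r(y)\big)_+\,\mathrm dr\qquad\text{on }V.
\end{equation}
Extend $b$ and $\ell_r$ to $\R^{n-1}$ by \eqref{Eq_ext}. By (O1), the extensions $\widehat b$ and $\widehat\ell_r$ form definable families of uniformly Lipschitz functions, indexed by $(s,R)$ and $(s,R,r)$ respectively. By the induction hypothesis, they all belong to $\DC(C_1)$ for a single constant $C_1$. By Lemma~\ref{Le_DC}(1), each function $(y,t)\mapsto(t-\widehat\ell_r(y))_+$ belongs to $\DC(2+2C_1)$.

The extension $\widehat\ell_r$ is still nondecreasing in $r$. Hence $\int_{-1}^1(t-\widehat\ell_r(y))_+\,\mathrm dr$ is a pointwise limit of Riemann sums, and it belongs to $\DC(4+4C_1)$ by Lemma~\ref{Le_DC}(1)--(2). By \eqref{Eq_layer}, $f$ agrees on $V$ with a member of $\DC(5+5C_1)$.

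\medskip\noindent\textbf{Step 4: gluing.}
We have found constants $N$ and $C_2$, and a splitting of $\B_R$ into $N$ pieces, such that $f$ agrees on the $i$-th piece with some $F_i\in\DC(C_2)$. By continuity, the equality holds on the closure of the piece. These closures are definable and cover $\B_R$. By o-minimality, every segment in $\B_R$ can be cut into finitely many closed segments, each contained in one closure. By Lemma~\ref{Le_DC}(3), $f$ agrees on $\B_R$ with a member of $\DC(3N^3C_2)$. Letting $R\to\infty$ and using Lemma~\ref{Le_DC}(2) gives $f\in\DC(3N^3C_2)$.
\end{proof}

\begin{coro}\label{Coro_DC}
A definable function on an open convex subset of $\Rn$ is a difference of two convex functions if and only if it is locally Lipschitz.
\end{coro}
\begin{proof}
Finite convex functions on open sets are locally Lipschitz. Conversely, \eqref{Eq_ext} and Theorem~\ref{The_DC} show that a locally Lipschitz definable function is DC near every point. A function that is locally DC on an open convex set is DC on that set \citep{hartman1959}.
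\end{proof}

\begin{rmk}
The semialgebraic $1$-Lipschitz functions described by a given number of polynomials of given degree form a definable family. For them, $C$ depends only on $n$ and these two numbers, and not on the coefficients. Some dependence on the family is necessary, since a sawtooth with $N$ teeth needs $C$ of order $N$.
\end{rmk}

\subsection{Conservative Fields and a Discrete Chain Rule}

At a point of nonsmoothness, AD may return a vector outside the Clarke subdifferential. We now extend Theorem~\ref{The_DC} to cover such vectors.

\begin{assumpt}\label{Ass_family}
The functions $\{f_s\}_{s\in\Theta}$ and the mappings $\{\D_s\}_{s\in\Theta}$ form definable families. For every $s\in\Theta$, $\D_s$ is a convex-valued conservative field for $f_s$.
\end{assumpt}

This holds for a fixed network architecture built from definable blocks, with $\D_s$ the convex hull of the field generated by AD \citep{bolte2021}. It also holds for any finite collection of definable losses with their Clarke subdifferentials. For $R\in(0,\infty]$, put
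\[
p_R(s):=\sup\{\norm v:\ v\in\D_s(x),\ x\in\B_R\}.
\]
The next proof uses the fact that a definable conservative field differs from the Clarke subdifferential only by vectors normal to strata \citep{bolte2021,lewis2021}. We rederive it to obtain uniformity in the parameters.

\begin{theo}\label{The_field}
Under Assumption~\ref{Ass_family}, there is a constant $K\ge1$ with the following property. For every $s\in\Theta$ and $R\in(0,\infty]$ with $p_R(s)<\infty$, there are convex functions $\psi_1,\psi_2$ on $\Rn$ such that $\Lip\psi_1+\Lip\psi_2\le Kp_R(s)$ and
\[
f_s(x)=\psi_1(x)-\psi_2(x),\qquad\D_s(x)\subseteq\partial\psi_1(x)-\partial\psi_2(x)\qquad\text{for all }x\in\B_R.
\]
\end{theo}
\begin{proof}
Write $p=p_R(s)$. The case $p=0$ is trivial. Otherwise $f_s/p$ is $1$-Lipschitz on $\B_R$, and its extensions \eqref{Eq_ext} form a definable family indexed by $(s,R)$. By Theorem~\ref{The_DC}, $f_s=\varphi_1-\varphi_2$ on $\B_R$, where $\varphi_1,\varphi_2$ are convex, $\Lip\varphi_1+\Lip\varphi_2\le Cp$, and $C$ is independent of $(s,R)$.

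Set $Z_n=\B_R$. For $d=n,\dots,0$, let $S_d$ be the set of $x\in Z_d$ such that $Z_d$ is a $d$-dimensional $C^1$ submanifold near $x$ and $\D_s(x)-\D_s(x)$ is orthogonal to its tangent space at $x$. Put $Z_{d-1}=Z_d\setminus S_d$. By (O1), these sets form definable families.

We claim that $\dim Z_d\le d$ implies $\dim Z_{d-1}<d$. If not, then by (O3) and (O4) there is a nonempty, relatively open manifold part of $Z_d$ carrying continuous selections $v,v'$ of $\D_s$ whose difference is nowhere normal to $Z_d$. Along some short $C^1$ curve $\gamma$ in this part, we then have $\inner{v(\gamma)-v'(\gamma),\gamma'}>0$. This contradicts Definition~\ref{Defin_field}. Hence $Z_{-1}=\emptyset$, and $S_0,\dots,S_n$ partition $\B_R$.

Apply Theorem~\ref{The_DC} to $\dist(\cdot,Z_d)$, taken to be zero if $Z_d$ is empty. After enlarging $C$, we can write it as $h_d-h_d'$, with $h_d,h_d'$ convex and $C$-Lipschitz. Let $x\in S_d$, let $N_x$ be the normal space of $Z_d$ at $x$, and let $N_x^1$ be the closed unit ball of $N_x$. The directional derivative of $\dist(\cdot,Z_d)$ at $x$ in a direction $u$ is the norm of the projection of $u$ onto $N_x$. This is the support function of $N_x^1$, so $\partial h_d(x)=\partial h_d'(x)+N_x^1$. Consequently,
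\begin{equation}\label{Eq_normal}
2N_x^1\subseteq\partial h_d(x)-\partial h_d(x).
\end{equation}

Define $\psi_i=\varphi_i+p\sum_{d=0}^nh_d$ for $i=1,2$. Let $x\in S_d$ and $v\in\D_s(x)$, and pick $v_0\in\partial f_s(x)$. Then $v_0\in\partial\varphi_1(x)-\partial\varphi_2(x)$. Also $v_0\in\D_s(x)$, so $v-v_0\in2pN_x^1$. By \eqref{Eq_normal} and the convex sum rule, $v\in\partial\psi_1(x)-\partial\psi_2(x)$. The theorem holds with $K=\max\{1,(2n+3)C\}$.
\end{proof}

Conversely, $\partial\psi_1-\partial\psi_2$ is always conservative for $\psi_1-\psi_2$. The local inclusion in Theorem~\ref{The_field} therefore characterizes conservativity among definable, locally bounded, graph-closed mappings with nonempty values.

A DC function has a derivative of bounded variation along curves of bounded turning \citep[see][]{vesely1989}. The following proposition is a discrete counterpart of this fact.

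\begin{prop}\label{Prop_chain}
Suppose Assumption~\ref{Ass_family} holds and $p_R(s)<\infty$. Let $x_0,\dots,x_T\in\B_R$, $d_k=x_{k+1}-x_k$, and $v_k\in\D_s(x_k)$. Then
\[
\sum_{k=0}^{T-1}\big|f_s(x_{k+1})-f_s(x_k)-\inner{v_k,d_k}\big|\le Kp_R(s)\Big(\norm{d_0}+\norm{d_{T-1}}+\sum_{k=1}^{T-1}\norm{d_k-d_{k-1}}\Big).
\]
\end{prop}
\begin{proof}
By Theorem~\ref{The_field}, $v_k=w_{1,k}-w_{2,k}$ with $w_{i,k}\in\partial\psi_i(x_k)$. Convexity gives
\[
0\le\psi_i(x_{k+1})-\psi_i(x_k)-\inner{w_{i,k},d_k}\le\inner{w_{i,k+1}-w_{i,k},d_k}.
\]
Put $w_k=w_{1,k}+w_{2,k}$, so that $\norm{w_k}\le Kp_R(s)$. The sum in the statement is at most
\[
\sum_{k=0}^{T-1}\inner{w_{k+1}-w_k,d_k}=\inner{w_T,d_{T-1}}-\inner{w_0,d_0}-\sum_{k=1}^{T-1}\inner{w_k,d_k-d_{k-1}},
\]
and the claim follows.
\end{proof}

\section{Applications: Complexity Guarantees for Adam}\label{Section_4}

We now return to \eqref{UNP}, under the following standing assumption.

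\begin{assumpt}\label{Ass_oracle}
Assumption~\ref{Ass_family} holds, and $P$ is a Borel probability measure on $\Theta$. The functions $s\mapsto f_s(0)$ and $p_R$ are $P$-integrable for every $R<\infty$. The oracle $\chi(x,s)\in\D_s(x)$ is Borel measurable.
\end{assumpt}

The Aumann integral $\D_f(x):=\E[\D_s(x)]$ is then a convex-valued conservative field for $f$ \citep[Theorem 3.10]{bolte2023}. It contains $\bar\chi(x):=\E[\chi(x,s)]$. Integrating Proposition~\ref{Prop_chain} over $s$ shows that it also holds for $f$ and $v_k=\bar\chi(x_k)$, with $\E[p_R]$ in place of $p_R(s)$. The constant $K$ does not depend on $P$.

With independent samples $s_k\sim P$ and $g_k=\chi(x_k,s_k)$, we study the iteration
\begin{equation}\label{ADAM}\tag{ADAM}
\boxed{\begin{aligned}
m_{k+1}&=(1-a_k)m_k+a_kg_k,\\
v_{k+1}&=(1-b_k)v_k+b_kg_k^2,\\
x_{k+1}&=x_k-\eta_k\,m_{k+1}/\phi(v_{k+1}).
\end{aligned}}
\end{equation}
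Here $v_0\ge0$, $\nu>0$ is the stabilizer, and $\phi(v)$ is either $\sqrt v+\nu$ or $\sqrt{v+\nu^2}$. The parameters satisfy
\begin{equation}\label{Eq_param}
0<b_k\le a_k\le1,\qquad0<\eta_{k+1}\le\eta_k,\qquad\frac{\eta_{k+1}}{a_{k+1}}\le\frac{\eta_k}{a_k}+\eta_{k+1}.
\end{equation}
The algorithm of \citet{kingma2015} with constant stepsize, written in terms of its bias-corrected moments, is the case
\begin{equation}\label{Eq_original}
m_0=v_0=0,\qquad\eta_k=\eta,\qquad\frac1{a_k}=\sum_{j=0}^k\beta_1^j,\qquad\frac1{b_k}=\sum_{j=0}^k\beta_2^j .
\end{equation}
It satisfies \eqref{Eq_param} whenever $0\le\beta_1\le\beta_2<1$.

\subsection{A Descent Inequality}

With the convention $\eta_{-1}=\eta_0$, define
\begin{gather*}
u_k=\frac{m_k}{\phi(v_k)},\qquad z_k=\frac{g_k}{\phi(v_{k+1})},\qquad r_k=\frac{\phi(v_k)}{\phi(v_{k+1})},\qquad Q_k=\inner{m_k,u_k},\\
d_k=-\eta_ku_{k+1},\qquad t_k=\norm{d_k-d_{k-1}},\qquad\xi_k=g_k-\bar\chi(x_k),\\
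E_k=f(x_{k+1})-f(x_k)-\inner{\bar\chi(x_k),d_k},\qquad e_k=|E_k|+\norm{\xi_k}t_k .
\end{gather*}
Note that $\norm{u_k}^2\le Q_k/\nu$. We use a discrete version of the Lyapunov function of \citet{barakat2021} and \citet{xiao2024},
\[
\Phi_k=f(x_k)+\lambda_kQ_k,\qquad\lambda_k=\frac{\eta_k}{2a_k}-\frac{3\eta_k}8\ge0 .
\]

\begin{lem}\label{Le_descent}
Under \eqref{Eq_param}, the following inequalities hold coordinatewise:
\begin{equation}\label{Eq_turn}
|u_{k+1}-u_k|\le a_k|z_k|+\big(a_k+(1-r_k)_+\big)|u_k|,\qquad(1-r_k)_+\le\sqrt{a_k}\,|z_k| .
\end{equation}
Moreover,
\begin{equation}\label{Eq_descent}
\Phi_{k+1}\le\Phi_k-\tfrac14\eta_kQ_{k+1}-\inner{\xi_k,d_{k-1}}+e_k .
\end{equation}
\end{lem}
\begin{proof}
Both choices of $\phi$ are increasing. They satisfy $\phi(\lambda v)\ge\sqrt\lambda\,\phi(v)$ for $\lambda\in[0,1]$, and $\phi(v+v')\le\phi(v)+\sqrt{v'}$. Since $(1-a_k)v_k\le v_{k+1}\le v_k+a_kg_k^2$, we obtain the second inequality in \eqref{Eq_turn}, together with
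\begin{equation}\label{Eq_ratio}
\sqrt{1-a_k}\;r_k\le1 .
\end{equation}
Hence $0\le1-(1-a_k)r_k\le a_k+(1-r_k)_+$. The first inequality in \eqref{Eq_turn} now follows from $u_{k+1}=(1-a_k)r_ku_k+a_kz_k$.

Next, $a_k\inner{g_k,u_{k+1}}=Q_{k+1}-(1-a_k)\inner{m_k,u_{k+1}}$. The Cauchy--Schwarz inequality with weights $1/\phi(v_{k+1})$, combined with \eqref{Eq_ratio}, gives
\[
(1-a_k)\inner{m_k,u_{k+1}}\le(1-a_k)^{3/4}\sqrt{Q_kQ_{k+1}}\le\big(\tfrac12-\tfrac38a_k\big)(Q_k+Q_{k+1}).
\]
Multiplying by $\eta_k/a_k$, we find $-\inner{g_k,d_k}\ge(\lambda_k+\frac34\eta_k)Q_{k+1}-\lambda_kQ_k$. By \eqref{Eq_param}, $\lambda_{k+1}\le\lambda_k+\frac12\eta_k$. Finally,
\[
f(x_{k+1})-f(x_k)=E_k+\inner{g_k,d_k}-\inner{\xi_k,d_{k-1}}-\inner{\xi_k,d_k-d_{k-1}}.
\]
Combining these three facts proves \eqref{Eq_descent}.
\end{proof}

We will also use the following identity, obtained by summing the recursion for $m_k$. It converts small momentum into stationarity. For $k<k'$,
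\begin{equation}\label{Eq_window}
\sum_{j=k}^{k'-1}a_j\bar\chi(x_j)=m_{k'}-m_k+\sum_{j=k}^{k'-1}a_jm_j-\sum_{j=k}^{k'-1}a_j\xi_j .
\end{equation}

\subsection{Complexity with a Constant Stepsize}

\begin{theo}\label{The_complexity}
Suppose Assumption~\ref{Ass_oracle} holds, $\E[p_\infty^2]\le G^2$, and $f(x_0)-\inf f\le\Delta$. Put $L=KG$ and $c=10^{-8}$. Let $0<\nu\le L$, $\omega=L/\nu$, $0<\epsilon\le L$ and $0<\delta\le\Delta/L$. Run \eqref{ADAM} with \eqref{Eq_original} and $\beta_1=1-a$, in either of the following regimes.
\begin{enumerate}
\item Take any $\beta_2\in[\beta_1,1)$, and
\[
a=\frac{c\,\epsilon^2}{\omega^3L^2},\qquad\eta=\frac{a\delta L}{\epsilon\sqrt\omega},\qquad T=\left\lceil\frac{\omega^{7/2}\Delta L^2}{c^2\,\delta\epsilon^3}\right\rceil .
\]
\item Assume that $p_\infty\le G$ almost surely and $\log(1+\omega)\le L^2/\epsilon^2$. Take $\beta_2=\beta_1$, and
\[
a=\frac{c\,\epsilon^2}{nL^2},\qquad\eta=a\delta\sqrt{\frac cn},\qquad T=\left\lceil\frac{n^{3/2}\Delta L^3}{c^{5/2}\,\delta\epsilon^4}\right\rceil .
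\]
\end{enumerate}
Let $W=\lceil1/a\rceil$, and draw $\kappa$ uniformly from $\{W,\dots,T-W\}$, independently of the samples. Then each of the following events has probability at least $7/8$:
\[
x_\kappa\text{ is $(\delta,\epsilon)$-stationary for }\D_f,\qquad\qquad\max_{k\le T}f(x_k)<\inf f+2000\Delta .
\]
\end{theo}

The first regime gives the order $\delta^{-1}\epsilon^{-3}$ for every fixed stabilizer. The second gives a bound that does not depend on the stabilizer, which may be exponentially small. We have not optimized the numerical constants.

\begin{proof}
Put $\mathcal E=c\epsilon^2/L$. In both regimes $T=\lceil\Delta/(\eta\mathcal E)\rceil$. Since $\delta\le\Delta/L$, the quantity $a\Delta/(\eta\mathcal E)$ is at least $\sqrt\omega L/(c\epsilon)$ in the first regime, and at least $\sqrt nL^2/(c^{3/2}\epsilon^2)$ in the second. Thus $aT\ge1/c$ and $1/a\le(aT)^6$. It follows that $T\ge4W$ and $1+\log T\le1+7\log(aT)\le aT$. Also $a\le a_k\le a+1/(k+1)$ by \eqref{Eq_original}. Therefore
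\begin{equation}\label{Eq_sums}
\sum_{k<T}a_k\le2aT,\qquad\Delta\le\eta T\mathcal E\le2\Delta .
\end{equation}
All expectations below are finite, since $\E\norm{m_k}^2\le G^2$ and $\phi\ge\nu$.

\medskip\noindent\textbf{Step 1: the accumulated error.}
Since $d_{-1}=0$, we have $\norm{d_0}=t_0$ and $\norm{d_{T-1}}\le\sum_{k<T}t_k$. Proposition~\ref{Prop_chain} gives
\begin{equation}\label{Eq_error}
\sum_{k<T}e_k\le\sum_{k<T}(2L+\norm{\xi_k})\,t_k,\qquad t_k=\eta\norm{u_{k+1}-u_k}.
\end{equation}

Consider the first regime. Conditionally on the past, $2L+\norm{\xi_k}$ and $\norm{z_k}$ have second moments at most $9L^2$ and $\omega^2$. By \eqref{Eq_turn} and the conditional Cauchy--Schwarz inequality,
\[
\E[(2L+\norm{\xi_k})t_k]\le3L\eta\,\E\big[a_k\omega+a_k\norm{u_k}+\sqrt{a_k}\,\omega\norm{u_k}\big].
\]
We have $\E\norm{u_k}\le\omega$. Also $3L\omega\sqrt{a_k}\norm{u_k}\le Q_k/8+18L\omega^3a_k$, because $\norm{u_k}^2\le Q_k/\nu$. The right-hand side is therefore at most $24L\omega^3\eta a_k+\frac\eta8\E Q_k$. Note that $L\omega^3a=\mathcal E$.

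Consider the second regime, in which $a_k=b_k$. We argue in a single coordinate. Jensen's inequality gives $m_k^2\le v_k$, so $|u_k|\le1$. We have $a_kg_k^2=(1-a_k)(v_{k+1}-v_k)+a_kv_{k+1}$, and $\phi(v)^2-v$ is nondecreasing. Hence
\[
a_kz_k^2\le a_k+(1-r_k^2)_+\le a_k+2(1-r_k)_+ .
\]
Using $|z_k|\le(1+z_k^2)/2$ in \eqref{Eq_turn}, we obtain $|u_{k+1}-u_k|\le2a_k+2(1-r_k)_+$.

Moreover, $(1-r_k)_+\le a_k-\log r_k$. This is clear if $r_k\le1$. If $r_k>1$, then $k\ge1$ and $a_k\le2/3$, so \eqref{Eq_ratio} gives $\log r_k\le-\frac12\log(1-a_k)\le a_k$. The logarithms telescope, and $\phi(v_T)\le L+\nu$. Thus
\[
\sum_{k<T}|u_{k+1}-u_k|\le4\sum_{k<T}a_k+2\log(1+\omega)\le10aT .
\]
Summing over the coordinates and using $\norm{\xi_k}\le2L$ bounds \eqref{Eq_error} by $40Ln\eta aT=40\eta T\mathcal E$.

By \eqref{Eq_sums} and $Q_0=0$, both regimes therefore satisfy
\begin{equation}\label{Eq_total}
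\E\sum_{k<T}e_k\le96\Delta+\frac\eta8\sum_{k=1}^T\E Q_k .
\end{equation}

\noindent\textbf{Step 2: descent.}
The terms $\inner{\xi_k,d_{k-1}}$ are martingale differences. Summing \eqref{Eq_descent} gives $\frac\eta4\sum_{k=1}^T\E Q_k\le\Delta+\E\sum_{k<T}e_k$. With \eqref{Eq_total} and \eqref{Eq_sums}, this yields
\[
\frac1T\sum_{k=1}^T\E Q_k\le800\,\mathcal E,\qquad\E\sum_{k<T}e_k\le193\Delta .
\]
Let $\tau$ be the first index with $f(x_\tau)\ge\inf f+2000\Delta$, truncated at $T$. Summing \eqref{Eq_descent} up to $\tau$ gives $\E[f(x_\tau)-\inf f]\le194\Delta$. Markov's inequality proves the claim about the second event.

\medskip\noindent\textbf{Step 3: stationarity.}
Let $\bar m$ and $\bar u$ be the averages of $\E\norm{m_k}$ and $\E\norm{u_k}$ over $1\le k\le T$. We have $\norm{m_k}^2\le Q_k(\norm{v_k}_1^{1/2}+\nu)$ and $\E\norm{v_k}_1\le L^2$. The Cauchy--Schwarz inequality gives
\[
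\bar m\le\sqrt{1600L\mathcal E}=40\sqrt c\,\epsilon .
\]
Also $\bar u\le\sqrt{800\mathcal E/\nu}$ in the first regime, and $\bar u\le\sqrt n$ in the second. In both cases $\eta\bar u\le29\sqrt c\,a\delta$.

Let $I=\{\kappa,\dots,\kappa+W-1\}$. For $j\in I$ we have $a\le a_j\le2a$, so $\sum_{j\in I}a_j\ge1$. Define
\[
S=\frac{\big\|\sum_{j\in I}a_j\bar\chi(x_j)\big\|}{\sum_{j\in I}a_j},\qquad\rho=\sum_{j\in I}\norm{d_j}.
\]
The index $\kappa$ is uniform on at least $T/2$ values. Hence $\E\norm{m_{\kappa+j}}\le2\bar m$ and $\E\norm{u_{\kappa+j}}\le2\bar u$ for $0\le j\le W$. By \eqref{Eq_window}, the orthogonality of the $\xi_j$, and $W\le2/a$,
\[
\E S\le2\bar m(2+2aW)+2aL\sqrt W\le483\sqrt c\,\epsilon,\qquad\E\rho\le2W\eta\bar u\le116\sqrt c\,\delta .
\]
By Markov's inequality, $S\le\epsilon$ and $\rho\le\delta$ hold together with probability at least $1-599\sqrt c>7/8$. In that event, $S$ is the norm of a convex combination of elements of $\D_f$ at points within distance $\delta$ of $x_\kappa$.
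\end{proof}

Network losses are usually only locally Lipschitz. Coercivity, which weight decay provides for a nonnegative loss, makes up for this.

\begin{coro}\label{Coro_local}
Suppose Assumption~\ref{Ass_oracle} holds, $f$ is coercive, and $\E[p_R^2]<\infty$ for all $R<\infty$. Fix $x_0$ and $\nu>0$. Then there is a constant $C$ with the following property. For all $\delta,\epsilon\in(0,1/C]$, Adam with \eqref{Eq_original} and suitable $\eta,\beta_1,\beta_2$ returns a $(\delta,\epsilon)$-stationary point for $\D_f$ with probability at least $3/4$, after at most $C\delta^{-1}\epsilon^{-3}$ iterations.
\end{coro}
\begin{proof}
Let $\Delta>f(x_0)-\inf f$. Choose $R$ such that $\{f\le\inf f+2000\Delta\}\subseteq(-R+1,R-1)^n$, and let $\Pi$ be the projection onto $[-R,R]^n$. The functions $f_s\circ\Pi$, with the convex hulls of the fields given by the chain rule, satisfy the hypotheses of Theorem~\ref{The_complexity} for some $G\ge\nu$. Inside the open cube $(-R,R)^n$, the functions, fields and oracles are unchanged.

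Apply the first regime with $\delta\le1$. With probability at least $3/4$ both events occur. The second event forces all iterates to lie in $(-R+1,R-1)^n$. They then coincide with the iterates for $f$, and the closed $\delta$-ball about $x_\kappa$ lies in the open cube.
\end{proof}

\begin{rmk}
Take $\Theta$ to be a single point and $\D_s=\partial f$. Theorem~\ref{The_complexity} then says that deterministic Adam produces Goldstein stationary points of every lower bounded Lipschitz definable function within $O(\delta^{-1}\epsilon^{-3})$ iterations. The exponents do not depend on the dimension, on a stratification, or on the structure. They match the order that is optimal over all Lipschitz functions, but we do not claim optimality for a fixed definable family.
\end{rmk}

\section{Applications: Stability without the Sard Property}\label{Section_5}

We now take the coupled diminishing parameters of \citet{xiao2024},
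\begin{equation}\label{Eq_diminish}
\eta_k=\eta_0(k+1)^{-\theta},\qquad a_k=\tau_1\eta_k,\qquad b_k=\tau_2\eta_k,\qquad0<\tau_2\le\tau_1<1/\eta_0 .
\end{equation}
They satisfy \eqref{Eq_param}. For sufficiently small stepsizes, \citet{xiao2023} proved boundedness with high probability. The next theorem gives almost sure boundedness for every $\eta_0>0$, and its parameters do not involve $K$.

\begin{assumpt}\label{Ass_growth}
The function $f$ is coercive. There are $C_0,p\ge0$ such that, for almost every $s$, $p_R(s)\le C_0(1+R)^p$ for all $R<\infty$.
\end{assumpt}

For example, this holds for a ReLU network with squared or cross-entropy loss, weight decay, and any data distribution of bounded support.

\begin{theo}\label{The_stability}
Suppose Assumptions~\ref{Ass_oracle} and~\ref{Ass_growth} hold. Run \eqref{ADAM} with \eqref{Eq_diminish}, where $\frac{1+4p}{2+4p}<\theta\le1$, from any $(x_0,m_0,v_0)\in\Rn\times\Rn\times\Rn_+$. Then, almost surely, $\{(x_k,m_k,v_k)\}$ is bounded, $\{f(x_k)\}$ converges, and every cluster point $\bar x$ of $\{x_k\}$ satisfies $0\in\D_f(\bar x)$. For Lebesgue almost every $(x_0,m_0,v_0)$, the last conclusion holds with $\partial f$ in place of $\D_f$.
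\end{theo}
\begin{proof}
Below, $C$ denotes deterministic constants that may depend on the initial point.

\medskip\noindent\textbf{Step 1: a priori growth.}
Let $\Gamma=\max\{\tau_1/\tau_2,\norm{m_0}^2/\nu^2\}$. Since $m_{k+1}^2\le(1-a_k)m_k^2+a_kg_k^2$ and $b_k\le a_k\le\Gamma b_k$, induction gives $m_k^2\le\Gamma(v_k+\nu^2)$ coordinatewise. Hence $\norm{u_k}\le C$ and $\norm{d_k}\le C\eta_k$. It follows that $x_0,\dots,x_{2k+1}$ lie in $\B_{R_k}$, where $R_k=C(k+1)^{1-\theta}\log(k+2)$.

Put $L_k=\max\{1,KC_0(1+R_k)^p\}$. This sequence is nondecreasing, and $\norm{g_k}\le L_k$ and $\norm{\xi_k}\le2L_k$. The condition on $\theta$ says that $4p(1-\theta)-2\theta<-1$. Therefore
\begin{equation}\label{Eq_summable}
\sum_kL_k^4\eta_k^2<\infty,\qquad L_k\eta_k\le C(k+1)^{-1/2}.
\end{equation}
In particular, the martingales $M_T=\sum_{k<T}\inner{\xi_k,d_{k-1}}$ and $\sum_{k<T}a_k\xi_k$ are bounded in $L^2$, and they converge almost surely.

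\medskip\noindent\textbf{Step 2: boundedness.}
We have $\eta_{k-1}-\eta_k\le C\eta_k^2$ and $\norm{z_k}\le L_k/\nu$. By \eqref{Eq_turn},
\[
t_k\le CL_k\eta_k^2+CL_k\eta_k^{3/2}\sqrt{Q_k},\qquad\text{and hence}\qquad3L_kt_k\le CL_k^4\eta_k^2+\tfrac18\eta_kQ_k .
\]
Apply Proposition~\ref{Prop_chain} to each block of steps $2^j-1\le k<\min\{2^{j+1}-1,T\}$, with radius $R_{2^j-1}$. The two end terms of the $j$-th block contribute at most $CL_{2^j-1}\eta_{2^j-1}$, which is summable by \eqref{Eq_summable}. Thus, for every $T$,
\begin{equation}\label{Eq_pathwise}
\sum_{k<T}e_k\le C+3\sum_{k<T}L_kt_k\le C+\frac18\sum_{k<T}\eta_kQ_{k+1},
\end{equation}
where we also used that $\eta_k$ is nonincreasing. Summing \eqref{Eq_descent} now gives
\[
\Phi_T+\frac18\sum_{k<T}\eta_kQ_{k+1}\le C-M_T .
\]
Almost surely, the right-hand side is bounded. By coercivity, $\{x_k\}$ is bounded, and then so are $\{g_k\}$, $\{m_k\}$ and $\{v_k\}$. Also $\sum_k\eta_kQ_{k+1}<\infty$, so $\sum_ke_k<\infty$ by \eqref{Eq_pathwise}. The sequence $\Phi_k+M_k-\sum_{j<k}e_j$ is nonincreasing and bounded below. Hence $\Phi_k$ converges.

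\medskip\noindent\textbf{Step 3: stationarity.}
Since $\{v_k\}$ is bounded, $\sum_k\eta_k\norm{m_{k+1}}^2<\infty$. Along the sample path we also have $\norm{m_{k+1}-m_k}=O(\eta_k)$, while $\eta_k\to0$ and $\sum_k\eta_k=\infty$. This forces $m_k\to0$. Indeed, each late index at which $\norm{m_k}$ exceeds a fixed positive level starts a block that contributes a fixed positive amount to the series. As $\lambda_k$ is bounded, $f(x_k)=\Phi_k-\lambda_kQ_k$ converges.

Given $k$, let $k'$ be the least index with $\sum_{j=k}^{k'-1}a_j\ge1$. This sum is at most $2$. The right-hand side of \eqref{Eq_window} therefore tends to zero as $k\to\infty$, and so does
\[
\sum_{j=k}^{k'-1}\norm{d_j}\le\frac2{\tau_1\nu}\sup_{j>k}\norm{m_j}.
\]
Let $\bar x$ be a cluster point. Along a subsequence, we obtain convex combinations of the vectors $\bar\chi(x_j)\in\D_f(x_j)$ that tend to zero, taken at points that tend to $\bar x$. Since $\D_f$ is locally bounded and has closed graph and convex values, $0\in\D_f(\bar x)$.

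\medskip\noindent\textbf{Step 4: Clarke stationarity.}
Outside a Borel null set $Z\subset\Rn$, we have $\bar\chi(x)=\nabla f(x)\in\partial f(x)$. Fix the samples. One iteration is the composition of two maps. The first keeps $x$ fixed and acts on $(m,v)$ by an injective affine map, because $a_k,b_k<1$. The second keeps $(m,v)$ fixed and translates $x$. By Fubini's theorem, the preimage of a null set under either map is null. Hence the initial triples for which some $x_k$ lies in $Z$ form a null set.

A second application of Fubini's theorem shows that, for almost every initial triple, almost surely no iterate lies in $Z$. Step 3 then applies with $\partial f$ in place of $\D_f$.
\end{proof}

\section{Conclusion}\label{Section_6}

Definability has mostly served to prove asymptotic statements about nonsmooth training, through stratifications and the chain rule along curves. We have shown that it also implies a convex structure from which quantitative statements follow.
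\begin{itemize}
\item \textbf{A structure theorem.} Definable Lipschitz functions are differences of Lipschitz convex functions, and definable conservative fields lie in differences of convex subdifferentials. Both statements are uniform over definable families in any o-minimal structure.
\item \textbf{Complexity of Adam.} With a constant stepsize and no randomization of the update, Adam finds $(\delta,\epsilon)$-stationary points in $O(\delta^{-1}\epsilon^{-3})$ iterations, for an arbitrary data distribution satisfying the stated moment bounds.
\item \textbf{Stability of Adam.} For coercive losses of polynomial growth, boundedness of the iterates is a conclusion instead of a hypothesis, and the weak Sard property is not needed.
\end{itemize}

Several questions remain. The constant $K$ depends on the family and can be very large, and we have no useful estimate of it for specific architectures. Because of the integral in \eqref{Eq_layer}, the convex functions we construct need not be definable, and we do not know whether a definable choice always exists. Finally, our guarantees require $\beta_1$ to approach one and the gradients to have at least a finite second moment. They do not cover fixed default momentum parameters or noise that is merely integrable.

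\begin{thebibliography}{99}\small

\bibitem[Ba\v{c}\'ak and Borwein(2011)]{bacak2011}
M.~Ba\v{c}\'ak and J.~M. Borwein. On difference convexity of locally Lipschitz functions. \emph{Optimization}, 60:961--978, 2011.

\bibitem[Barakat and Bianchi(2021)]{barakat2021}
A.~Barakat and P.~Bianchi. Convergence and dynamical behavior of the ADAM algorithm for nonconvex stochastic optimization. \emph{SIAM Journal on Optimization}, 31:244--274, 2021.

\bibitem[Bolte and Pauwels(2021)]{bolte2021}
J.~Bolte and E.~Pauwels. Conservative set valued fields, automatic differentiation, stochastic gradient methods and deep learning. \emph{Mathematical Programming}, 188:19--51, 2021.

\bibitem[Bolte et~al.(2023)]{bolte2023}
J.~Bolte, T.~Le, and E.~Pauwels. Subgradient sampling for nonsmooth nonconvex minimization. \emph{SIAM Journal on Optimization}, 33:2542--2569, 2023.

\bibitem[Chzhen and Schechtman(2026)]{chzhen2026}
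E.~Chzhen and S.~Schechtman. On convergence rates of subgradient descent on semialgebraic functions. arXiv:2604.17060, 2026.

\bibitem[Cutkosky et~al.(2023)]{cutkosky2023}
A.~Cutkosky, H.~Mehta, and F.~Orabona. Optimal stochastic non-smooth non-convex optimization through online-to-non-convex conversion. In \emph{International Conference on Machine Learning}, 2023.

\bibitem[Davis et~al.(2020)]{davis2020}
D.~Davis, D.~Drusvyatskiy, S.~Kakade, and J.~D. Lee. Stochastic subgradient method converges on tame functions. \emph{Foundations of Computational Mathematics}, 20:119--154, 2020.

\bibitem[Hartman(1959)]{hartman1959}
P.~Hartman. On functions representable as a difference of convex functions. \emph{Pacific Journal of Mathematics}, 9:707--713, 1959.

\bibitem[Jordan et~al.(2023)]{jordan2023}
M.~I. Jordan, G.~Kornowski, T.~Lin, O.~Shamir, and M.~Zampetakis. Deterministic nonsmooth nonconvex optimization. In \emph{Conference on Learning Theory}, 2023.

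\bibitem[Kingma and Ba(2015)]{kingma2015}
D.~P. Kingma and J.~Ba. Adam: A method for stochastic optimization. In \emph{International Conference on Learning Representations}, 2015.

\bibitem[Kong and Lewis(2024)]{kong2024}
S.~Kong and A.~S. Lewis. The cost of nonconvexity in deterministic nonsmooth optimization. \emph{Mathematics of Operations Research}, 49, 2024.

\bibitem[Kornowski(2026)]{kornowski2026}
G.~Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780, 2026.

\bibitem[Kurdyka(1992)]{kurdyka1992}
K.~Kurdyka. On a subanalytic stratification satisfying a Whitney property with exponent 1. In \emph{Real Algebraic Geometry}, Lecture Notes in Mathematics 1524. Springer, 1992.

\bibitem[Kurdyka and Parusi\'nski(2006)]{kurdyka2006}
K.~Kurdyka and A.~Parusi\'nski. Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture. \emph{Advanced Studies in Pure Mathematics}, 43:137--177, 2006.

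\bibitem[Lai and Song(2025)]{lai2025}
L.~Lai and M.~Song. On the diameter of subgradient sequences in o-minimal structures. arXiv:2511.06868, 2025.

\bibitem[Lewis and Tian(2021)]{lewis2021}
A.~S. Lewis and T.~Tian. The structure of conservative gradient fields. \emph{SIAM Journal on Optimization}, 31:2080--2083, 2021.

\bibitem[Liu(2026)]{liu2026}
Z.~Liu. Adam converges in nonsmooth nonconvex optimization. arXiv:2606.22326, 2026.

\bibitem[van~den Dries(1998)]{vdd1998}
L.~van~den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem[van~den Dries and Miller(1996)]{vdd1996}
L.~van~den Dries and C.~Miller. Geometric categories and o-minimal structures. \emph{Duke Mathematical Journal}, 84:497--540, 1996.

\bibitem[Vesel\'y and Zaj\'{\i}\v{c}ek(1989)]{vesely1989}
L.~Vesel\'y and L.~Zaj\'{\i}\v{c}ek. Delta-convex mappings between Banach spaces and applications. \emph{Dissertationes Mathematicae}, 289, 1989.

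\bibitem[Xiao et~al.(2023)]{xiao2023}
N.~Xiao, X.~Hu, and K.-C. Toh. Stochastic subgradient methods with guaranteed global stability in nonsmooth nonconvex optimization. arXiv:2307.10053, 2023.

\bibitem[Xiao et~al.(2024)]{xiao2024}
N.~Xiao, X.~Hu, X.~Liu, and K.-C. Toh. Adam-family methods for nonsmooth optimization with convergence guarantees. \emph{Journal of Machine Learning Research}, 25, 2024. arXiv:2305.03938.

\bibitem[Zhang et~al.(2020)]{zhang2020}
J.~Zhang, H.~Lin, S.~Jegelka, S.~Sra, and A.~Jadbabaie. Complexity of finding stationary points of nonconvex nonsmooth functions. In \emph{International Conference on Machine Learning}, 2020.

\end{thebibliography}

\end{document}
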